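\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mK}{\mathbb{K}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\te}{\theta}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}
\newenvironment{proof}[1][Proof]{\par\noindent\textbf{#1:} }{\hfill$\Box$\par\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
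\newtheorem{remarks}[theorem]{Remarks}

\title{A Nonperturbative Reducibility Theorem\\ in Arbitrary Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study one-frequency Schr\"odinger operators on a strip of any width, with an
analytic matrix potential that is close to a constant. The closeness condition
is explicit and does not involve the frequency. For every Diophantine frequency
we prove that the Schr\"odinger cocycle is reducible at all complex energies
outside a set of Hausdorff dimension zero. Neither nondegeneracy nor
self-adjointness is assumed. This extends Puig's nonperturbative version of
Eliasson's theorem. The proof rests on a second result, the extension of
Avila's almost reducibility theorem from $SL(2,\mR)$ to $GL(d,\mC)$, for every
$d$ and every irrational frequency.
\end{abstract}

\tableofcontents

\section{Introduction. Main results}

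Quasi-periodic Schr\"odinger operators on the line with one frequency and a
small analytic potential are by now well understood. Much of this understanding
comes from tools attached to $SL(2,\mR)$, such as the rotation number. Far less
is known for systems with several channels, which describe coupled chains and
wires of finite cross-section. These are given by the operators
\begin{equation}\label{eq:op}
(H_{V,\omega,\phi}x)_n=x_{n+1}+x_{n-1}+V(2\pi\omega n+\phi)x_n,
\qquad x_n\in\mC^m,\ n\in\mZ.
\end{equation}
Here $m$ is the \emph{width} of the strip, the \emph{potential} $V$ is an
analytic $m\times m$ matrix function on $\mT=\mR/2\pi\mZ$, and the
\emph{frequency} $\omega$ is irrational. It is \emph{Diophantine} if
$|\sin\pi k\omega|>c|k|^{-\tau}$ for some $c,\tau>0$ and all integers $k\neq0$.
We write
\[
\alpha=2\pi\omega,\qquad f_+(\te)=f(\te+\alpha),\qquad
|f|_\rho=\sup_{|\Im\te|<\rho}|f(\te)|,
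\]
with the operator norm on matrices.

A \emph{cocycle} $(A,\omega)$, or simply $A$, is an analytic map
$A:\mT\to GL(d,\mC)$, regarded as the linear system
$u_{n+1}=A(\te+n\alpha)u_n$. The equation $H_{V,\omega,\phi}x=ax$, with
\emph{energy} $a\in\mC$, corresponds to the \emph{Schr\"odinger cocycle}
\[
A_{a,V}(\te)=\begin{pmatrix}a-V(\te)&-I\\ I&0\end{pmatrix},\qquad d=2m.
\]
An analytic $Z:\mT\to GL(d,\mC)$ \emph{conjugates} $A$ to $Z_+^{-1}AZ$. The
cocycle is \emph{reducible} if it is conjugated to a constant. It is
\emph{almost reducible} if there are $Z_j$, holomorphic and invertible on a
fixed strip around $\mT$, such that $(Z_j)_+^{-1}AZ_j$ converges uniformly on
that strip to a constant in $GL(d,\mC)$.

Consider first $m=1$ and real $V$. Eliasson \cite{E92} proved reducibility for
almost every energy when $V$ is small in terms of the Diophantine constants of
$\omega$. Puig \cite{P} showed that a condition $|V|_\rho<\eps_0(\rho)$,
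independent of these constants, is enough; see also Avila \& Krikorian
\cite{AK}. Avila \& Jitomirskaya \cite{AJ} then obtained the whole of Eliasson's
theory in this nonperturbative regime. Liouville frequencies were treated by
Avila, Fayad \& Krikorian \cite{AFK} and by Hou \& You \cite{HY}. Finally, Avila
\cite{A10,A23} proved his Almost Reducibility Conjecture, according to which
subcritical $SL(2,\mR)$ cocycles are almost reducible. Ge \cite{G} gave another
proof for Schr\"odinger cocycles whose frequency is not exponentially Liouville.

For noncompact groups in higher dimension, the results we know of are
perturbative. Almost reducibility near constants is due to Eliasson \cite{E01}
and Chavaudret \cite{C}. Reducibility for almost every parameter has required,
besides smallness in terms of $\omega$, a nondegeneracy condition on the
unperturbed eigenvalues. See Krikorian \cite{K} for compact groups, Her \& You
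\cite{HeY}, and the recent applications to long-range operators in
\cite{WXYZ,LWYZ}. Our main result removes both restrictions for the operators
(\ref{eq:op}).

\begin{theorem}\label{res:main}
Let $\rho>0$ and $m\geq1$. Let $V$ be a complex $m\times m$ potential,
holomorphic for $|\Im\te|<\rho$, such that
\[
|V-V_0|_\rho<\eps_0:=\frac{\rho^2}{256\,m^6}
\]
for some constant Hermitian matrix $V_0$.
\begin{enumerate}
\item[(i)] For every Diophantine $\omega$ there is a set $\cE\subset\mC$ of
Hausdorff dimension zero such that $(A_{a,V},\omega)$ is reducible for all
$a\in\mC\setminus\cE$. In particular it is reducible for almost all $a\in\mR$.
\item[(ii)] For every irrational $\omega$ and every $a\in\mC$, the cocycle
$(A_{a,V},\omega)$ is almost reducible.
\end{enumerate}
\end{theorem}

\begin{remarks}\mbox{}
\begin{enumerate}
\item The theorem of \cite{P} is the almost everywhere statement for $m=1$,
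$V_0=0$ and real $V$ (for real conjugations see Corollary \ref{res:bloch}). The
real scalar case is essentially covered by the work quoted above. The point of
Theorem \ref{res:main} is that $m$ and the matrix structure of $V$ are arbitrary.
\item Taking for $V_0$ the Laplacian of a finite graph $G$ gives Schr\"odinger
operators on $\mZ\times G$. One may also take $V_0=0$. Then all channels have
the same unperturbed multipliers at all energies, so that nondegeneracy fails
identically. In this case (i) seems to be new for $m\geq2$ even if $\eps_0$ is
allowed to depend on $\omega$.
\item The set $\cE$ can be uncountable already for $m=1$ \cite{E92,P}. We give
no arithmetic description of it. We have not optimized $\eps_0$, and the strips
on which the conjugations are defined may be thinner than that of $V$.
\end{enumerate}
\end{remarks}

Smallness enters only through the following property. Let
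$\gamma_1(y)\geq\dots\geq\gamma_d(y)$ be the Lyapunov exponents of
$(A(\cdot+\ii y),\omega)$. We call $(A,\omega)$ \emph{flat} if every $\gamma_i$
is constant near $y=0$. An $SL(2,\mR)$ cocycle is subcritical in the sense of
\cite{A15} exactly when it is flat with zero exponents.

\begin{theorem}\label{res:arc}
Let $\omega$ be irrational. An analytic cocycle with values in $GL(d,\mC)$ is
almost reducible if, and only if, it is flat.
\end{theorem}

For $SL(2,\mR)$ this is Avila's theorem, which also provides real conjugations.
Hou, Pan \& Zhou \cite{HPZ} proved it for $SO(3,\mR)$, and they indicate that
their method applies to other compact groups. We use neither of these results,
nor any {\sc kam} scheme.

The step from almost reducibility to reducibility works for general families.
One good parameter takes the place of the nondegeneracy condition.

\begin{theorem}\label{res:family}
Let $\omega$ be Diophantine and $\Omega\subset\mC$ a connected open set. Let
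$A_a(\te)\in GL(d,\mC)$ be holomorphic for $a\in\Omega$ and $|\Im\te|<\rho$.
Assume that all the cocycles $(A_a,\omega)$ are flat and that one of them is the
identity. Then $(A_a,\omega)$ is reducible for all $a$ outside a set of
Hausdorff dimension zero.
\end{theorem}

In Theorem \ref{res:main} the good parameter will be $a=\infty$. We give two
applications. The first is a nonperturbative form, for one frequency, of the
almost reducibility theorems of \cite{E01,C}.

\begin{corollary}\label{res:local}
Given $A_0\in GL(d,\mC)$ and $\rho>0$, there is $\eps>0$ such that $(A,\omega)$
is flat and almost reducible whenever $|A-A_0|_\rho<\eps$ and $\omega$ is
irrational.
\end{corollary}

Thus Theorem \ref{res:family} applies to $\exp(aF(\te))$, for any analytic $F$,
on a disc of parameters that does not depend on $\omega$. The second application
concerns the eigenvalue equation.

\begin{corollary}\label{res:bloch}
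In the setting of Theorem \ref{res:main}(i), let $a\in\mR\setminus\cE$. If $a$
is in the spectrum of $H_{V,\omega,\phi}$, then $H_{V,\omega,\phi}x=ax$ has a
Bloch wave solution $x_n=e^{\ii\varphi n}f(2\pi\omega n+\phi)$, with
$\varphi\in\mR$ and $f\not\equiv0$ analytic. If $V$ is real on $\mT$, the
reducing conjugation can be chosen as a real analytic map
$\mR/4\pi\mZ\to SL(2m,\mR)$.
\end{corollary}

Section \ref{sec:prelim} collects the tools. In Section \ref{sec:arc} we build a
complete system of approximate Bloch waves and prove Theorem \ref{res:arc}. In
Section \ref{sec:main} we show that resonances are the only obstruction to
reducibility, and that a resonance shared by too many parameters spreads to all
of them. This yields Theorems \ref{res:main} and \ref{res:family}. The
corollaries are proved in Section \ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

We write $S_h=\{|\Im\te|\leq h\}$, $\|f\|$ for the supremum of $|f|$ on $\mT$,
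and $\hat f_k$ for Fourier coefficients. The iterates of a cocycle $B$ are given
by $B_0=I$ and $B_{n+1}(\te)=B(\te+n\alpha)B_n(\te)$, $n\in\mZ$. Its
\emph{contragredient} is $B^\vee=(B^t)^{-1}$, and $\Ad B$ is the cocycle
$X\mapsto BXB^{-1}$ on matrices. The positive constants $C$ and $c$ may change
from line to line.

\subsection{Flat and neutral cocycles}

We need the following results of Avila, Jitomirskaya \& Sadel. Recall that a
continuous invariant splitting is \emph{dominated} if some iterate expands every
unit vector of each bundle more than any unit vector of the next one.

\begin{theorem}[{\cite[Theorems 1.2, 1.4, 1.5]{AJS}}]\label{res:ajs}
Let $\omega$ be irrational and $A$ an analytic cocycle. Consider the convex
functions $L_k(y)=\gamma_1(y)+\dots+\gamma_k(y)$.
\begin{enumerate}
\item The one-sided derivatives of $L_k$ are rational, with denominator at most
$d$.
\item If $\gamma_k(0)>\gamma_{k+1}(0)$ and $L_k$ is affine near $0$, there is a
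dominated splitting into bundles of dimensions $k$ and $d-k$.
\item The Lyapunov exponents are continuous in $A$ for the analytic topology.
\end{enumerate}
\end{theorem}

As Avila observed for $d=2$ \cite{A15}, the first item forces flatness near
constants.

\begin{lemma}\label{res:flat}
Let $G\subset\mR$ have at most $d$ elements and let $\delta<\rho/(2d^3)$. If
$\operatorname{dist}(\gamma_i(y),G)\leq\delta$ for all $i$ and all $|y|<\rho$,
then $A$ is flat. In particular, under the hypothesis of Theorem \ref{res:main},
$(A_{a,V},\omega)$ is flat for all $a\in\mC$ and all irrational $\omega$.
\end{lemma}

\begin{proof}
Each $\gamma_i$ is continuous, so it varies by at most $2d\delta$. Hence $L_k$
varies by at most $2d^2\delta<\rho/d$. By Theorem \ref{res:ajs}, $L_k$ is
piecewise affine. If it were not constant near $0$, we would have
$L_k(y)-L_k(0)\geq|y|/d$ on one side of $0$, which is impossible for $|y|$ close
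to $\rho$.

For $A_{a,V}$, put $\eps=|V-V_0|_\rho$. Write the eigenvalues of the normal
matrix $a-V_0$ as $2\cosh z_i$, and let $g_i=\operatorname{Re}z_i$ and
$G=\{\pm g_1,\dots,\pm g_m\}$. If $\operatorname{Re}z=g$, then
\[
|2\cosh z-2\cosh z_i|
=4\Big|\sinh\frac{z+z_i}2\,\sinh\frac{z-z_i}2\Big|\geq|g+g_i|\,|g-g_i|.
\]
So, if $\operatorname{dist}(g,G)>\sqrt\eps$ and $|\Im\te|<\rho$, the operator
\[
(w_n)\mapsto\big(e^gw_{n+1}+e^{-g}w_{n-1}+(V(\te+n\alpha)-a)w_n\big)
\]
is invertible on $\ell^2$. It remains invertible when $\ell^2$ is given a weight
$e^{-\eta|n|}$ with $\eta$ small, so it annihilates no nonzero sequence of
subexponential growth. If $g$ were a Lyapunov exponent, Oseledets' theorem would
produce such a sequence, $w_n=e^{-gn}x_n$. The first part therefore applies with
$d=2m$ and $\delta=\sqrt\eps$.
\end{proof}

A cocycle $B$, holomorphic and invertible near $S_h$, is \emph{neutral on $S_h$}
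if $|B_n|_h\leq e^{o(|n|)}$ as $n\to\pm\infty$. It is \emph{neutral} if this
holds for some $h>0$. Then $B^\vee$ and $\Ad B$ are neutral too. By
submultiplicativity, for each $\eta>0$ all $B'$ in some
$|\cdot|_h$-neighbourhood of $B$ satisfy
\begin{equation}\label{eq:growth}
|B'_n|_h\leq C_\eta e^{\eta|n|},\qquad n\in\mZ.
\end{equation}

\begin{lemma}\label{res:split}
Let $A_a$ be a holomorphic family of cocycles. Assume that $A_{a_0}$ is flat,
with distinct exponents $g_1>\dots>g_p$. For $a$ near $a_0$ there is a
conjugation of $A_a$ to $\bigoplus_ie^{g_i}B^{(i)}_a$, holomorphic in $a$ and in
$\te$ on a fixed strip, such that each $B^{(i)}_{a_0}$ is neutral.
\end{lemma}

\begin{proof}
By Theorem \ref{res:ajs} the Oseledets splitting of $A_{a_0}$ is dominated. By
the cone criterion it persists for $A_a(\cdot+\ii y)$ with $(a,y)$ near
$(a_0,0)$. The bundles are holomorphic in $(a,\te)$, because the fast and slow
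flags are locally uniform limits of iterates of holomorphic ones; see
\cite[Section 3]{AJS}. A complex bundle over $\mT$ has a continuous frame.
Approximating it by trigonometric polynomials and projecting onto the bundle, we
get a holomorphic frame near $\{a_0\}\times\mT$. This gives the conjugation.

By flatness and domination, all exponents of $B^{(i)}_{a_0}(\cdot\pm\ii h)$
vanish for small $h$. Unique ergodicity gives uniform subexponential bounds for
the iterates on these two circles \cite{F}. The maximum principle extends them
to $S_h$.
\end{proof}

\subsection{The dual operator and its determinants}

Bloch waves of $B$ are eigenfunctions of the operator
\[
(Tf)(\te)=B(\te-\alpha)f(\te-\alpha),\qquad
\widehat{(Tf)}_k=e^{-\ii k\alpha}\sum_l\hat B_{k-l}\hat f_l .
\]
The second formula is a first-order form of Aubry duality. Note that
\begin{equation}\label{eq:cov}
T(e^{\ii k\te}f)=e^{-\ii k\alpha}e^{\ii k\te}Tf.
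\end{equation}
For an operator $Y$ on $\ell^2(\mZ,\mC^d)$ and a finite interval $J\subset\mZ$,
let $Y_J$ be its compression to $J$. We denote by $\adj$ the adjugate matrix.
The next estimate plays the role of the bounds on minors in Bourgain \&
Jitomirskaya \cite{BJ}.

\begin{lemma}\label{res:det}
Let $B$ be neutral on $S_h$ and let $\eta>0$. If $|B'-B|_h$ is small enough and
$|J|$ is large enough, the operator $T'$ of $B'$ satisfies
\[
|\det(\la-T'_J)|\leq e^{2d\eta|J|},\qquad
|\adj(\la-T'_J)_{kl}|\leq e^{2d\eta|J|-h|k-l|}
\]
for all $|\la|\leq e^\eta$ and all $d\times d$ blocks, indexed by $k,l\in J$.
\end{lemma}

\begin{proof}
By the maximum principle we may take $|\la|=e^\eta$. By (\ref{eq:cov}) we may
assume that $J$ starts at $0$. Let $T^y$ be the operator of $B(\cdot+\ii y)$,
$y=\pm h$, and let $X=\la-T^y$. The spectral radius of $T^y$ on $\ell^2$ is at
most $1$, so
\[
X=\la\exp\Big(-\sum_{n\geq1}\frac{(T^y)^n}{n\la^n}\Big).
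\]
These operators lie in the $C^*$-algebra generated by the shift, by
$\operatorname{diag}(e^{\ii k\alpha})$ and by the constant matrices. This algebra
has the trace $\operatorname{tr}Y=\lim|J|^{-1}\Tr Y_J$. The $k$-th diagonal block
of $(T^y)^n$ is $e^{-\ii kn\alpha}$ times a fixed matrix, so
$\operatorname{tr}(T^y)^n=0$ for $n\geq1$. The identity
$\operatorname{tr}\log|e^Y|=\operatorname{Re}\operatorname{tr}Y$ of Fuglede \&
Kadison \cite{FK} now gives $\frac12\operatorname{tr}\log X^*X=d\eta$.

Fix $\delta\in(0,1)$ with $X^*X\geq\delta^2$ for all these $\la$ and $y$, and put
$\psi(x)=\frac12\log\max(x,\delta^2)$. Then
\[
|J|^{-1}\Tr\psi(X_J^*X_J)\longrightarrow\operatorname{tr}\psi(X^*X)=d\eta,
\]
uniformly in $\la$. Indeed, such a convergence is clear for polynomial $\psi$ and
banded $X$, and it extends by uniform approximation. Replacing $B$ by $B'$ moves
each singular value of $X_J$ by at most $|B'-B|_h$. Hence the singular values
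$s_i$ of $\la-(T')^y_J$ satisfy
$\delta^{-1}\prod_i\max(s_i,\delta)\leq e^{2d\eta|J|}$. This quantity bounds both
the determinant and the norm of the adjugate. Finally, $(T')^y_J$ is the
conjugate of $T'_J$ by $\operatorname{diag}(e^{-ky})$, which gives the factor
$e^{-h|k-l|}$.
\end{proof}

\subsection{Two estimates from potential theory}

Let $q_n$ be the denominators of the convergents of $\omega$ and
$\beta=\limsup q_n^{-1}\log q_{n+1}$. Diophantine frequencies have $\beta=0$. We
recall that
\begin{equation}\label{eq:cf}
|e^{\ii k\alpha}-1|\geq2/q_n\qquad\text{for }0<|k|<q_n.
\end{equation}
Both lemmas below are of a standard kind. The first one allows Lagrange
interpolation along an orbit, as in Jitomirskaya \cite{J}.

\begin{lemma}\label{res:lagrange}
Let $\beta=0$ and $\zeta_l=e^{\ii l\alpha}$, $1\leq l\leq L$. Let $\zeta_{l(z)}$
be a point of this set closest to $z$. Then, uniformly for $|z|\leq2$,
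\[
\sum_{l\neq l(z)}\log|z-\zeta_l|=L\log^+|z|+o(L).
\]
In particular $\|f\|\leq e^{o(M)}\max_{0\leq n\leq2M}|f(n\alpha)|$ for every
trigonometric polynomial $f$ with frequencies in an interval $[k-M,k+M]$.
\end{lemma}

\begin{proof}
Let $q_n\leq L<q_{n+1}$ and let $\nu(t)$ count the $\zeta_l$ with
$|z-\zeta_l|<t$. By (\ref{eq:cf}), $\nu(t)\leq CL\max(t,1/q_n)$, and
$\nu(t)\leq1$ for $t\leq1/q_{n+1}$. So replacing each $|z-\zeta_l|$ by
$\max(|z-\zeta_l|,\eps)$ changes the sum by
\[
\int_0^\eps\max(\nu(t)-1,0)\frac{dt}t
\leq C\eps L+CL\,\frac{\log q_{n+1}}{q_n}=C\eps L+o(L).
\]
Apply equidistribution to the modified sum and let $\eps\to0$. The last
assertion follows from Lagrange's formula.
\end{proof}

\begin{lemma}[Cartan's estimate]\label{res:cartan}
Let $0<\sigma\leq1$. Let $Q$ be a square of side $\ell$, and let $w\geq0$ be
superharmonic on the concentric disc of radius $4\ell$. If $w\leq w_1$ at some
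point of $Q$, then $\{w\geq t\}\cap Q$ can be covered by discs with radii
satisfying $\sum r_i^\sigma\leq C\ell^\sigma e^{-ct/w_1}$. The constants depend
only on $\sigma$.
\end{lemma}

\begin{proof}
Rescale to the unit disc. Let $\mu$ be the Riesz measure of $w$, restricted to
$|z|<1/2$. The Riesz representation and Harnack's inequality give
$\mu(\mC)\leq Cw_1$ and $w(z)\leq Cw_1-\int\log|z-\zeta|\,d\mu(\zeta)$ on $Q$.
Let $0<R<1$. Suppose that for all $r$ the disc of centre $z\in Q$ and radius $r$
has mass at most $\mu(\mC)(r/R)^\sigma$. Then $w(z)\leq Cw_1(1+\log(1/R))$. By
Vitali's lemma, the remaining points are covered by discs with
$\sum r_i^\sigma\leq(5R)^\sigma$. Take $R=Ce^{-ct/w_1}$; the claim is trivial if
this number is at least $1$.
\end{proof}

\section{Proof of Theorem \ref{res:arc}}\label{sec:arc}

We prove a quantitative statement, which will be needed again in Section
\ref{sec:main}.

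\begin{proposition}\label{res:quant}
Let $B$ be neutral on $S_{4h}$.
\begin{enumerate}
\item[(a)] Let $\beta=0$, $|B^j-B|_{4h}\to0$ and $N_j\to\infty$. Along a
subsequence there are $Z_j$, holomorphic and invertible on $S_h$, and constant
matrices $\Lambda_j$ such that
\[
\log|Z_j^{\pm1}|_h\leq CN_j,\qquad
N_j^{-1}\log|B^jZ_j-(Z_j)_+\Lambda_j|_h\to-\infty .
\]
\item[(b)] If $\beta>0$, the same holds for $B^j=B$ and some sequence
$N_j\to\infty$.
\end{enumerate}
\end{proposition}

In case (b) we fix a sequence of denominators $q=q^{(j)}\to\infty$ with
$\operatorname{dist}(q\omega,\mZ)\leq e^{-cq}$. We often omit the index $j$. Thus
$T$ is the operator of $B^j$. It acts on vector or matrix functions that are
continuous on $S_{2h}$ and holomorphic inside.

\subsection{An approximate resolvent}

We first approximate $(\la-T)^{-1}I$ by rational functions $F_\nu/p_\nu$.

\begin{lemma}\label{res:resolvent}
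There are $C,c>0$ such that the following holds for each fixed $r\geq10$ and all
large $j$. Put $N=N_j$ in case (a) and $N=q/r$ in case (b). There are at most
$rN$ monic polynomials $p_\nu(\la)$, of degree at most $CrN$, and polynomials
$F_\nu(\la)$ whose coefficients are matrix functions, such that:
\begin{enumerate}
\item[(R1)] If $|\log|\la||\geq1/r$, then $(\la-T)^{-1}$ exists and has norm at
most $e^N$.
\item[(R2)] If $|\la|\leq e^{3/r}$, then $|p_\nu(\la)|\leq e^{CN}$,
$|F_\nu(\la)|_{2h}\leq e^{CN}$ and
\[
|(\la-T)F_\nu(\la)-p_\nu(\la)I|_{2h}\leq e^{(C-cr)N}.
\]
\item[(R3)] If $|\log|\mu||\leq2/r$, there are $\nu$ and $\mu'$ with
$|\mu'-\mu|\leq e^{-N}$ and $|p_\nu(\mu')|\geq e^{-CN}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(R1) follows from (\ref{eq:growth}), with $\eta=1/(2r)$, and the Neumann series.
For (R3) we will use the points
\[
\mu_i=\mu\Big(1+\frac{i\,e^{-N}}{10d}\Big),\qquad i=1,\dots,5d.
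\]

\emph{Case (a).} Let $L=\lfloor rN\rfloor$ and $J_\nu=[\nu-2L,\nu+2L]$. Define
\[
p_\nu(\la)=\det(\la-T_{J_\nu}),\qquad
F_\nu(\la)=\sum_{k\in J_\nu}\adj(\la-T_{J_\nu})_{k0}\,e^{\ii k\te}.
\]
Our family is given by $1\leq\nu\leq L$. By Lemma \ref{res:det} with $\eta=3/r$,
we have $|p_\nu|\leq e^{CN}$, and the $k$-th Fourier coefficient of $F_\nu$ is at
most $e^{CN-4h|k|}$. The coefficients of $(\la-T)F_\nu-p_\nu I$ vanish on
$J_\nu\supset[-L,L]$, and elsewhere they are at most $|k|e^{CN-4h|k|}$. This
proves (R2).

By (\ref{eq:cov}), $|p_\nu(\la)|=|p_0(\la\zeta_\nu)|$. Consider the $5dL$ nodes
$x=\mu_i\zeta_\nu$. The polynomial $p_0$ is monic of degree $d(4L+1)<5dL$. Choose
$n\geq0$ so that $\la^np_0(\la)$ has degree $5dL-1$. Comparing leading
coefficients in Lagrange's formula gives
\[
1=\sum_x\frac{x^np_0(x)}{\prod_{x'\neq x}(x-x')}.
\]
All nodes satisfy $|\log|x||\leq3/r$, so $|x|^n\leq e^{CN}$. Nodes with
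different $i$ are at distance at least $ce^{-N}$. Lemma \ref{res:lagrange},
applied on each of the $5d$ circles, bounds the denominators from below by
$e^{-CN-o(L)}$. As $o(L)\leq N$ for large $j$, some node has
$|p_0(x)|\geq e^{-CN}$. This is (R3).

\emph{Case (b).} Here we use periodic approximation, following Avila
\cite{A10}. We have $B_q(\te+\alpha)=B(\te+q\alpha)B_q(\te)B(\te)^{-1}$. Hence
each coefficient $u$ of the characteristic polynomial of $B_q(\te)$ satisfies
$|u_+-u|_{3h}\leq e^{-cq}$, as well as $|u|_{4h}\leq e^{o(q)}$. Use the first
bound and (\ref{eq:cf}) for the modes $0<|k|<q$, and the second one for
$|k|\geq q$. This gives $|u-\hat u_0|_{2h}\leq e^{-cq}$.

Let $\chi$ be the average over $\mT$ of the characteristic polynomial. Since
$|T^{nq}I-B_q^n|_{2h}\leq e^{-cq}$ for $n\leq d$, the Cayley--Hamilton theorem
yields $|\chi(T^q)I|_{2h}\leq e^{-cq}$. So (R2) holds for the single pair
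\[
p(\la)=\chi(\la^q),\qquad F(\la)=\frac{p(\la)-p(T)}{\la-T}\,I,
\]
where the quotient is a polynomial in $\la$ and $T$. The numbers
$\mu_1^q,\dots,\mu_{d+1}^q$ are $e^{-CN}$-separated and $\chi$ is monic of degree
$d$. Lagrange's formula again gives (R3).
\end{proof}

We now let $r=r_j\to\infty$ so slowly that $r\leq N$ and that the conclusions of
the lemma hold for large $j$, both for $B^j$ and for $(B^j)^\vee$. In case (b)
this defines $N_j$. In both cases, for every $C$ and all large $j$,
\begin{equation}\label{eq:sep}
|e^{\ii k\alpha}-1|\geq e^{-N}\qquad\text{if }0<|k|\leq CN.
\end{equation}

\subsection{From approximate Bloch waves to almost reducibility}

To avoid keeping track of clusters of eigenvalues, we work modulo very small
errors, in Robinson's field of asymptotic numbers \cite{LR}. The strategy, which
is to split the identity into eigenfunctions and select a basis among them,
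resembles Dwork's treatment of $p$-adic exponents \cite{D}.

Fix a free ultrafilter on the indices $j$. Inequalities between sequences are
understood to hold on a set of the ultrafilter. A sequence is \emph{moderate} if
its norm is at most $e^{CN_j}$ for some $C$. It is \emph{negligible} if its norm
is at most $e^{-CN_j}$ for every $C$. Moderate complex sequences modulo
negligible ones form a field $\mK$. It is algebraically closed, since a monic
polynomial with moderate coefficients has moderate roots.

Let $\cM$ be the $\mK$-vector space of sequences of holomorphic $\mC^d$-valued
functions that are moderate on $S_{2h}$, modulo those that are negligible on
$\mT$. By the three circles theorem, the latter are negligible on $S_h$. A
\emph{point} is a sequence $\te=(\te_j)$ in $S_h$. Each $f\in\cM$ has a value
$f(\te)\in\mK^d$ at each point, and $f=0$ if all its values vanish. The operator
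$T$ acts on $\cM$ as a $\mK$-linear bijection. For $\la\in\mK^*$ put
$\cM_\la=\bigcup_n\ker(T-\la)^n$.

\begin{lemma}\label{res:span}
At every point, the values of the elements of $\bigoplus_\la\cM_\la$ span
$\mK^d$.
\end{lemma}

\begin{proof}
The $p_\nu$ have at most $CN^4$ zeros in total. Hence there is a square grid in
$\mC$, of mesh $e^{-N}$, whose lines stay at distance at least $e^{-2N}$ from all
of them. Consider the closed squares $Q$ of the grid that meet the annulus
$|\log|\la||\leq1/r$. There are at most $e^{3N}$ of them. All estimates below are
uniform in $Q$.

Apply (R3) to the centre of $Q$, obtaining $\nu=\nu(Q)$ and $\mu'$. Let $P_Q$ be
the monic polynomial formed with the zeros of $p_\nu$ in
$|\la-\mu'|<10e^{-N}$. By (R2) and Jensen's formula on
$|\la-\mu'|\leq e^{-N/2}$, the degree of $P_Q$ is bounded independently of $j$.
On the smaller disc, $p_\nu/P_Q$ has no zeros. Its modulus there is at most
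$e^{CN}$, by the maximum principle on the larger disc, and at $\mu'$ it is at
least $e^{-CN}$. Harnack's inequality gives $|p_\nu/P_Q|\geq e^{-CN}$ on $Q$.
Therefore $|p_\nu|\geq e^{-CN}$ on $\partial Q$, and
\[
G_Q=\frac1{2\pi\ii}\oint_{\partial Q}\frac{F_\nu(\la)}{p_\nu(\la)}\,d\la
\]
is moderate. By (R2), up to a negligible error,
\[
P_Q(T)F_\nu(\la)=P_Q(\la)F_\nu(\la)
-p_\nu(\la)\frac{P_Q(\la)-P_Q(T)}{\la-T}\,I.
\]
The right-hand side divided by $p_\nu$ is holomorphic on $Q$. So $P_Q(T)G_Q$ is
negligible.

We claim that $\sum_QG_Q-I$ is negligible. By (R1) and (R2),
$F_\nu-p_\nu(\la-T)^{-1}I$ is negligible wherever both apply. Thus
$p_{\nu'}F_\nu-p_\nu F_{\nu'}$ is negligible on $|\la|=e^{3/r}$, and hence inside
this circle. It follows that the integrals over an edge common to two squares
cancel, up to a negligible error. The other edges lie in the region of (R1), and
on them we may replace $F_\nu/p_\nu$ by $(\la-T)^{-1}I$. They bound a
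neighbourhood of the spectrum of $T$, so the resulting integral is $I$.

Now let $\te$ be a point and $\xi\neq0$ a row vector over $\mK$. For each $j$
choose the square that maximizes $|\xi_jG_Q(\te_j)|$. By the claim, the resulting
sequence $G$ has $\xi G(\te)\neq0$. Its columns are annihilated by a monic
polynomial in $T$ over $\mK$, so they belong to $\bigoplus_\la\cM_\la$. Thus no
nonzero linear form vanishes on all the values.
\end{proof}

\begin{proof}[Proof of Proposition \ref{res:quant}]
Let $\Gamma\subset\mK^*$ be the group of sequences $e^{\ii k_j\alpha}$ with
$k_j=O(N_j)$, and let $\Sigma$ be a set of representatives of $\mK^*/\Gamma$.
Put
\[
\cW=\bigoplus_{\la\in\Sigma}\cM_\la,\qquad
\cW^\vee=\bigoplus_{\la\in\Sigma}\cM^\vee_{1/\la},
\]
where $\cM^\vee_\la$ is defined with the operator $T^\vee$ of $(B^j)^\vee$. For
$k=O(N)$, multiplication by $e^{\ii k\te}$ maps $\cM_\la$ onto
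$\cM_{\la e^{-\ii k\alpha}}$ and multiplies values by nonzero scalars. So, by
Lemma \ref{res:span}, evaluation at any point maps both $\cW$ and $\cW^\vee$
onto $\mK^d$.

We show that $g^tf$ is constant for $f\in\cW$ and $g\in\cW^\vee$. It suffices to
take $f\in\cM_\la$ and $g\in\cM^\vee_{1/\la'}$ with $\la,\la'\in\Sigma$. If
$Uu=u(\cdot-\alpha)$, then
\[
(U-\la/\la')(g^tf)=(T^\vee g)^t(T-\la)f+\la\big((T^\vee-1/\la')g\big)^tf .
\]
Hence a power of $U-\la/\la'$ annihilates $u=g^tf$. For any sequence $k=(k_j)$ of
nonzero integers we obtain $(e^{-\ii k\alpha}-\la/\la')^n\hat u_k=0$ in $\mK$. If
$k=O(N)$, the first factor is nonzero, by the choice of $\Sigma$ when
$\la\neq\la'$ and by (\ref{eq:sep}) when $\la=\la'$. Otherwise $\hat u_k$ is
negligible because $|\hat u_k|\leq e^{CN-2h|k|}$. Thus $\max_{k\neq0}|\hat u_k|$
is negligible. Together with the same decay estimate, this shows that
$u-\hat u_0$ is negligible on $S_h$.

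Suppose that $f\in\cW$ vanishes at one point. Then $g^tf$ vanishes at all points
for all $g\in\cW^\vee$, and so $f=0$. Evaluation $\cW\to\mK^d$ is therefore
bijective at every point. Let the columns of $Z=(Z_j)$ be a basis of $\cW$. Since
$\cW$ is invariant, $TZ=Z\Lambda$ for a matrix $\Lambda$ over $\mK$. That is,
$B^jZ_j-(Z_j)_+\Lambda_j$ is negligible on $S_h$. Evaluating at the point where
$|\det Z_j|$ is minimal on $S_h$, we see that $Z_j^{-1}$ is moderate on $S_h$.
The sets of the ultrafilter are infinite, so a diagonal choice gives the
subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{res:arc}]
If $A$ is almost reducible, then by Theorem \ref{res:ajs} the $\gamma_i(y)$ are,
for all small $y$, the exponents of the limit constant. So $A$ is flat.

For the converse, Lemma \ref{res:split} reduces us to a neutral cocycle $B$.
Apply Proposition \ref{res:quant} with $B^j=B$. If $\Lambda_jv_j=\la_jv_j$ with
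$v_j\neq0$, then $\|(T-\la_j)Z_jv_j\|/\|Z_jv_j\|\to0$. The spectrum of $T$ on
continuous functions lies in the unit circle, so $|\la_j|\to1$. Make $\Lambda_j$
upper triangular by a unitary matrix. Then conjugate by
$\operatorname{diag}(1,\delta_j,\dots,\delta_j^{d-1})$, where
$\delta_j=e^{-C'N_j}$ and $C'$ is large. The off-diagonal entries and the error
now tend to zero. A subsequence converges on $S_h$ to a diagonal unitary matrix.
\end{proof}

\begin{corollary}\label{res:scale}
Let $\beta=0$ and let $B_a$ be a holomorphic family, with $B_{a_0}$ neutral on
$S_{4h}$. There is $C_0$ such that, for all $a$ in a fixed neighbourhood of $a_0$
and all $t\geq C_0^2$, there are $N\in[t/C_0,t]$, a holomorphic $Z$ and a
constant $\Lambda$ with
\begin{equation}\label{eq:scale}
|Z^{\pm1}|_h\leq e^N,\qquad|B_aZ-Z_+\Lambda|_h\leq e^{-20N}.
\end{equation}
\end{corollary}

\begin{proof}
Otherwise there are $a_j\to a_0$ and $t_j\geq j^2$ for which no
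$N\in[t_j/j,t_j]$ works. This contradicts Proposition \ref{res:quant}(a) with
$N_j=t_j/j$.
\end{proof}

\section{Proof of Theorems \ref{res:main} and \ref{res:family}}\label{sec:main}

Part (ii) of Theorem \ref{res:main} follows from Lemma \ref{res:flat} and Theorem
\ref{res:arc}. In the rest of this section $\omega$ is Diophantine.

\subsection{Resonances}

In the absence of a rotation number we describe resonances through approximate
solutions. For a cocycle $B$, $k\in\mZ$ and real $M\geq1$, put
\[
s_B(k,M)=\min\|f_+-Bf\|,
\]
the minimum being over the vector trigonometric polynomials with frequencies in
$[k-M,k+M]$ and $\|f\|=1$. For $0<b<1/2$, a pair of integers $(k,M)$ is a
\emph{$b$-resonance} of $B$ if
\[
|k|^b\leq M\leq|k|^{1-b}\qquad\text{and}\qquad s_B(k,M)\leq e^{-bM}.
\]
The cocycle is \emph{resonant} if, for some $b$, it has $b$-resonances with $|k|$
arbitrarily large. A family is \emph{resonant on a set} of parameters if this
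holds with the same $b$ and the same pairs throughout the set.

The identity is nonresonant, because for $B=I$ and $M<|k|$ the Diophantine
condition bounds $s_B(k,M)$ from below by a negative power of $|k|$. Resonance is
invariant under conjugation. Indeed, multiplying $f$ by the Fourier truncation of
order $M$ of the conjugation turns a $b$-resonance $(k,M)$ into a $b'$-resonance
$(k,2M)$, for large $|k|$.

We record how (\ref{eq:scale}) produces approximate solutions for $B=B_a$. Put
$C_1=20+30/h$. For large $N$, a function with $|f|_h\leq e^{3N}$ differs on $\mT$
by at most $e^{-20N}$ from its Fourier truncation of any order $\geq C_1N$. Call
$\mu$ a \emph{pseudo-eigenvalue} if the least singular value of $\Lambda-\mu$ is
at most $e^{-12N}$. Let $v$ and $\xi$ be the corresponding unit column and row
singular vectors. Then $f_\mu=Zv$ and $\psi_\mu=\xi Z^{-1}$ have norms between
$e^{-N}$ and $e^N$ at each point of $S_h$, and
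\begin{equation}\label{eq:pseudo}
\|Bf_\mu-\mu(f_\mu)_+\|\leq2e^{-11N},\qquad
\|(\psi_\mu)_+B-\mu\psi_\mu\|\leq2e^{-11N}.
\end{equation}

The next lemma localizes an approximate solution to a window whose length is
comparable to the logarithm of its accuracy.

\begin{lemma}\label{res:loc}
Let $B_a$ be a holomorphic family with $B_{a_0}$ neutral. There are
$c_0,t_0>0$ such that the following holds for all $a$ near $a_0$. If
$t\geq\max(t_0,\log^2M)$ and $s_{B_a}(k,M)\leq e^{-t}$, then there is $l$ with
$|l-k|\leq M+t$ and
\[
s_{B_a}(l,t)\leq e^{-c_0t},\qquad s_{B_a^\vee}(-l,t)\leq e^{-c_0t}.
\]
\end{lemma}

\begin{proof}
Take (\ref{eq:scale}) with $c_0t\leq N\leq t/C_1$, where $c_0=1/(C_0C_1)$. Let
$f$ attain $s_{B_a}(k,M)$, and let $g$ be the truncation of order $t$ of $Z^{-1}$
multiplied by $f$. Its frequencies are within $M+t$ of $k$, and
$\|g\|\geq e^{-N}/2$. Since $|\Lambda|\leq Ce^{2N}$, we also have
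$\|g_+-\Lambda g\|\leq e^{-17N}$. As $\log(M+t)=o(N)$, some coefficient satisfies
$|\hat g_l|\geq e^{-2N}$. So $\mu=e^{\ii l\alpha}$ is a pseudo-eigenvalue.
Truncate $f_\mu$ and $\psi_\mu^t$ at order $t$, and multiply them by
$e^{\ii l\te}$ and $e^{-\ii l\te}$ respectively. By (\ref{eq:pseudo}), both
minima are at most $e^{-N}$.
\end{proof}

\begin{corollary}\label{res:inherit}
Let $B$ be neutral and nonresonant. Then
\begin{equation}\label{eq:nonres}
s_B(k,|k|/2)>\exp(-|k|^{1/2})\qquad\text{for all large }|k|.
\end{equation}
If a constant subspace is invariant under $B$, the cocycles induced on it and on
the quotient are neutral and nonresonant.
\end{corollary}

\begin{proof}
For (\ref{eq:nonres}), apply Lemma \ref{res:loc} with
$t=\lfloor|k|^{1/2}\rfloor$. With $t=\lfloor bM\rfloor$, the lemma shows that a
neutral cocycle and its contragredient are resonant or nonresonant together. The
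assertion on the subspace is obvious. The quotient is the contragredient of a
restriction of $B^\vee$.
\end{proof}

\subsection{Nonresonance implies reducibility}

\begin{proposition}\label{res:red}
If $A$ is flat and $\Ad A$ is nonresonant, then $A$ is reducible.
\end{proposition}

\begin{proof}
For each block $B$ of Lemma \ref{res:split}, $\Ad B$ is a direct summand of a
conjugate of $\Ad A$. So it suffices to treat a neutral $B$ with $\Ad B$
nonresonant. We construct a Bloch wave and then triangularize, as in \cite{P}.

As in \cite{AJ}, we start from a bounded solution of the dual equation. The
spectrum of $T$ on $\ell^\infty(\mZ,\mC^d)$ lies in the unit circle, so it
consists of approximate eigenvalues. Take approximate eigenvectors of norm one.
Translate them, using (\ref{eq:cov}), so that the entry at $0$ has norm at least
$1/2$, and pass to a pointwise limit. We obtain $\la$ with $|\la|=1$ and a
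distribution $u$ with
\[
Bu=\la u_+,\qquad|\hat u_k|\leq1,\qquad|\hat u_0|\geq1/2 .
\]

We claim that $u$ is analytic. Given a large $|k|$, take (\ref{eq:scale}) with
$c|k|\leq N\leq|k|/(10C_1)$, and put $g=Z^{-1}u$. For all $l$,
\[
|\hat g_l|\leq Ce^N,\qquad
|(\Lambda-\la e^{\ii l\alpha})\hat g_l|\leq Ce^{-18N}.
\]
Suppose that $|\hat u_k|\geq e^{-N}$. Since $u=Zg$, there is $l$ with
$|l-k|\leq C_1N$ and $|\hat g_l|\geq e^{-3N}$. Then $\mu=\la e^{\ii l\alpha}$ is
a pseudo-eigenvalue. In the same way, $\hat u_0$ gives a pseudo-eigenvalue
$\mu'=\la e^{\ii l'\alpha}$ with $|l'|\leq C_1N$. By (\ref{eq:pseudo}), the
matrix function $X=e^{\ii(l-l')\te}f_\mu\psi_{\mu'}$ satisfies
\[
\|X\|\geq e^{-2N},\qquad\|X_+-BXB^{-1}\|\leq Ce^{-10N}.
\]
Truncating $f_\mu\psi_{\mu'}$ at order $C_1N$, we get
$s_{\Ad B}(k,|k|/2)\leq e^{-N}$. This contradicts (\ref{eq:nonres}). Hence
$|\hat u_k|<e^{-c|k|}$ for large $|k|$, as claimed.

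The function $u$ has no zero on $\mT$, since it would otherwise vanish on a dense
orbit. Complete it to an analytic frame. This conjugates $B$ to
\[
\begin{pmatrix}\la&x(\te)\\0&B'(\te)\end{pmatrix},
\]
where $B'$ is neutral. The cocycle $\Ad B'$ is a quotient of the restriction of
the adjoint cocycle to block triangular matrices. It is nonresonant by Corollary
\ref{res:inherit}. By induction on $d$, we may assume that $B'$ is constant.
Multiplying its generalized eigenspaces by suitable $e^{\ii k\te}$, we may also
assume that it has no eigenvalue $\la e^{-\ii k\alpha}$ with $k\neq0$.

Define row vectors by $\hat y_0=0$ and $\hat y_k(e^{\ii k\alpha}B'-\la)=\hat x_k$
for $k\neq0$. The constant cocycle $y\mapsto\la y(B')^{-1}$ is the restriction of
the adjoint cocycle to the upper right block. By (\ref{eq:nonres}),
$|\hat y_k|\leq C\exp(|k|^{1/2})|\hat x_k|$, so $y$ is analytic. Conjugation by
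$\left(\begin{smallmatrix}1&y\\0&I\end{smallmatrix}\right)$ replaces $x$ by its
average.
\end{proof}

\subsection{Propagation of resonances}

In this subsection $B_a$ is a holomorphic family of dimension $d$ with $B_{a_0}$
neutral, and $s_a=s_{B_a}$. We first show that $-\log s_a$ is comparable to a
positive superharmonic function of $a$.

\begin{lemma}\label{res:super}
For each $\delta>0$ there is a disc centred at $a_0$ with the following property.
For all large $M$ and all $k$ there is a function $w\geq0$ on the disc,
superharmonic or identically $+\infty$, such that
\[
-\log s_a(k,M)\leq w(a)\leq-d\log s_a(k,M)+\delta M .
\]
\end{lemma}

\begin{proof}
We may assume that $M$ is an integer. Choose the disc so that (\ref{eq:growth})
holds with $\eta=\delta/(4d+4)$, and put $K=e^{3\eta M}$. For $v\in\mC^d$, let
$f_{a,v}$ be the trigonometric polynomial with frequencies in $[k-M,k+M]$ such
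that
\[
f_{a,v}(n\alpha)=(B_a)_n(0)\,v,\qquad0\leq n\leq2M.
\]
Put $R_av=(f_{a,v})_+-B_af_{a,v}$. This is linear in $v$ and holomorphic in $a$.
By Lemma \ref{res:lagrange}, $|v|\leq\|f_{a,v}\|\leq K|v|$ and
$\|R_av\|\leq K|v|$ for large $M$.

Let $s=s_a(k,M)$ and $s'=\min_{|v|=1}\|R_av\|$. We claim that
\begin{equation}\label{eq:ss}
s\leq s'\leq2K^2s .
\end{equation}
The first inequality is clear, and so is the second when $Ks>1/2$. Otherwise let
$f$ attain $s$ and put $v=f(0)$. Iterating the approximate equation gives
$|f(n\alpha)-f_{a,v}(n\alpha)|\leq CMe^{2\eta M}s$ at the nodes. By Lemma
\ref{res:lagrange}, both $\|f-f_{a,v}\|$ and $\|R_av\|$ are at most $Ks$. Hence
$|v|\geq1/(2K)$, and (\ref{eq:ss}) follows.

Now let $\Delta(a)=\sup|\det(\ell_i(R_ae_n))_{i,n}|$, where $e_1,\dots,e_d$ is an
orthonormal basis of $\mC^d$ and the $\ell_i$ range over the functionals of norm
at most one on $C(\mT,\mC^d)$. This does not depend on the basis. The function
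$\Delta$ is continuous and is a supremum of moduli of holomorphic functions, so
$\log\Delta$ is subharmonic or identically $-\infty$. Moreover
\[
(s')^d\leq\Delta\leq d!\,K^{d-1}s' .
\]
For the lower bound, use the Hahn--Banach theorem to find $\ell_i$ with
$\ell_i(R_av)=s'v_i$. For the upper bound, let $e_1$ attain $s'$. By
(\ref{eq:ss}) and $s'\leq K$, the function $w=\log(2\,d!\,K^{d+1}/\Delta)$ has the
required properties.
\end{proof}

Given $0<\sigma\leq1$ and a half-open square $Q_0$, the \emph{content} of
$X\subset Q_0$ is
\[
\cH(X)=\inf\sum_i\ell(Q_i)^\sigma .
\]
The infimum is over countable covers of $X$ by dyadic subsquares of $Q_0$, and
$\ell(Q)$ is the side of $Q$ divided by that of $Q_0$. The content is countably
subadditive. Comparing areas shows that $\cH(Q)=\ell(Q)^\sigma$ for dyadic $Q$.
Sets of content zero have Hausdorff dimension at most $\sigma$.

\begin{proposition}\label{res:spread}
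Let $0<\sigma\leq1$ and $p\geq1$. Every small enough square $Q_0$ centred at
$a_0$ has the following property. Suppose that, for some $b$, there are pairs
$(k,M)$ with $|k|$ arbitrarily large such that
\[
\cH\{a\in Q_0:\ (k,M)\text{ is a $b$-resonance of }B_a\}\geq M^{-p}.
\]
Then the family is resonant on the whole of $Q_0$.
\end{proposition}

\begin{proof}
We alternate two steps. One enlarges the set of parameters at the cost of
accuracy, in the manner of the growth lemma of Krylov \& Safonov \cite{KS}. The
other restores the accuracy, relative to the window, by shortening the window.
With $c_0$ from Lemma \ref{res:loc}, put
\begin{align*}
X(k,M)&=\{a\in Q_0:\ s_a(k,M)\leq e^{-c_0M/2}\},\\
Y_\delta(k,M)&=\{a\in Q_0:\ s_a(k,M)\leq e^{-\delta M}\}.
\end{align*}

\emph{Shortening the window.} Let $0<\delta<1$ and let $M$ be large in terms of
$\delta$. Apply Lemma \ref{res:loc} with $t=\delta M$ to each
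$a\in Y_\delta(k,M)$. Each resulting interval $[l-t,l+t]$ is contained in one of
at most $10/\delta$ fixed intervals $[k'-2t,k'+2t]$ with $|k'-k|\leq2M$. For one
of these $k'$,
\begin{equation}\label{eq:shorten}
\cH(X(k',2\delta M))\geq\frac\delta{10}\,\cH(Y_\delta(k,M)).
\end{equation}

\emph{Enlarging the set.} Let $\delta<\min(c_0/2,1/4)$. Take $Q_0$ so small that
the disc of Lemma \ref{res:super} has radius at least ten times its side. Write
$X=X(k,M)$ and $Y=Y_\delta(k,M)$, with $M$ large. We have $w\geq c_0M/2$ on $X$
and $w\leq(d+1)\delta M$ on $Q_0\setminus Y$. By Lemma \ref{res:cartan}, every
dyadic square $Q\not\subset Y$ satisfies
\begin{equation}\label{eq:density}
\cH(X\cap Q)\leq\vartheta\,\ell(Q)^\sigma,\qquad\vartheta=Ce^{-c/\delta},
\end{equation}
where $C$ and $c$ depend only on $\sigma$, $d$ and $c_0$. We claim that
\begin{equation}\label{eq:enlarge}
\text{either}\quad Y=Q_0\quad\text{or}\quad\cH(X)\leq2\vartheta\,\cH(Y).
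\end{equation}
Suppose $Y\neq Q_0$. Since $s_a$ is continuous in $a$, the maximal dyadic squares
$Q_i\subset Y$ cover $X$. Applying (\ref{eq:density}) to their parents gives
$\cH(X\cap Q_i)\leq2\vartheta\ell(Q_i)^\sigma$. Consider any dyadic cover $\{P\}$
of $Y$. Each $Q_i$ either lies in some $P\not\subset Y$, or is covered by the
squares $P\subset Q_i$. In the latter case
$\ell(Q_i)^\sigma\leq\sum_{P\subset Q_i}\ell(P)^\sigma$. Therefore
\[
\cH(X)\leq\vartheta\sum_{P\not\subset Y}\ell(P)^\sigma
+2\vartheta\sum_{P\subset Y}\ell(P)^\sigma,
\]
which proves (\ref{eq:enlarge}).

\emph{Iteration.} Fix $\delta$ so small that
$\delta/(20\vartheta)\geq(2\delta)^{-2p}$, and then fix $Q_0$. These choices do
not depend on $b$. Let $(k,M)$ be as in the hypothesis. By (\ref{eq:shorten}),
with $b$ in place of $\delta$, there is a pair $(k_0,M_0)$ with $M_0=2bM$,
$|k_0-k|\leq2M$ and
\[
M_0^{2p}\,\cH(X(k_0,M_0))\geq cM^p .
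\]
As long as $Y_\delta(k_n,M_n)\neq Q_0$, (\ref{eq:enlarge}) and (\ref{eq:shorten})
give a new pair with $M_{n+1}=2\delta M_n$ and $|k_{n+1}-k_n|\leq2M_n$. By the
choice of $\delta$, the quantity $M_n^{2p}\,\cH(X(k_n,M_n))$ does not decrease.
Since $\cH\leq1$, we always have $M_n\geq cM^{1/2}$, so both steps remain
applicable if $|k|$ is large. But $M_n$ decreases geometrically, so the process
stops. At that moment
\[
Y_\delta(k_n,M_n)=Q_0,\qquad|k_n-k|\leq10M,\qquad cM^{1/2}\leq M_n\leq M .
\]
Thus $(k_n,\lfloor M_n\rfloor)$ is a $b'$-resonance throughout $Q_0$, with $b'$
independent of $k$.
\end{proof}

\subsection{End of the proofs}

Let $A_a$ be a holomorphic family of flat cocycles. A \emph{model} at a point
$a_0$ of the Riemann sphere is a holomorphic family $\cB_a$, defined near $a_0$,
with two properties. First, $\cB_{a_0}$ is neutral. Second, for finite $a$, a
holomorphic family of conjugations takes $\Ad A_a$ to the direct sum of $\cB_a$
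and of uniformly contracting or uniformly expanding cocycles. Lemma
\ref{res:split} provides the model $\cB_a=\bigoplus_i\Ad B_a^{(i)}$ at each finite
point.

For a contracting or expanding $B$, the operator $f\mapsto f_+-Bf$ has a bounded
inverse on continuous functions. Truncating the conjugations as before, we
obtain the following.
\begin{itemize}
\item[($*$)] Given $b$ and a compact set of finite parameters in the domain of a
model, there is $b'$ such that, on this set and for large $|k|$, if $(k,M)$ is a
$b$-resonance of one of $\Ad A_a$ and $\cB_a$, then $(k,2M)$ is a $b'$-resonance
of the other.
\end{itemize}

\begin{proposition}\label{res:global}
Let $\Omega$ be a connected open subset of the Riemann sphere. Let $A_a$,
$a\in\Omega\cap\mC$, be a holomorphic family of flat cocycles, with a model
chosen at every point of $\Omega$. Assume that the model at some $a_*\in\Omega$
has $\cB_{a_*}$ nonresonant. Then $A_a$ is reducible outside a set of Hausdorff
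dimension zero.
\end{proposition}

\begin{proof}
Let $\cP$ be the set of $a_0\in\Omega$ whose model is resonant on a neighbourhood
of $a_0$. It is open by ($*$). Let $a_0\in\Omega$ be in the closure of $\cP$.
Take the square $Q_0$ of Proposition \ref{res:spread} for the model at $a_0$,
with $\sigma=p=1$ (in the coordinate $1/a$ if $a_0=\infty$). By ($*$), this model
is resonant on some disc inside $Q_0$. A disc has positive content, so
$a_0\in\cP$. Thus $\cP$ is also closed. Since $a_*\notin\cP$, it is empty.

Let $\cE_b$ be the set of $a$ for which $\Ad A_a$ has $b$-resonances with $|k|$
arbitrarily large. Fix $b$, $\sigma$ and a finite $a_0$. Let $b'$ be given by
($*$) on a compact neighbourhood of $a_0$. Inside it, take $Q_0$ as in
Proposition \ref{res:spread}, with $p=3/b'$. Let $X_{k,M}$ be the set of
$a\in Q_0$ for which $(k,M)$ is a $b'$-resonance of the model. It is empty unless
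$|k|^{b'}\leq M\leq|k|$. Since $a_0\notin\cP$, for all large $|k|$ and all such
$M$ we have
\[
\cH(X_{k,M})<M^{-p}\leq|k|^{-3}.
\]
So $\sum_{k,M}\cH(X_{k,M})<\infty$. Every point of $\cE_b\cap Q_0$ lies in
infinitely many $X_{k,M}$, whence $\cH(\cE_b\cap Q_0)=0$. Countably many such
squares cover $\Omega\cap\mC$, so $\cE_b$ has dimension at most $\sigma$. As
$\sigma$ is arbitrary, $\cE=\bigcup_{n\geq3}\cE_{1/n}$ has dimension zero.
Outside $\cE$, Proposition \ref{res:red} applies.
\end{proof}

Theorem \ref{res:family} follows, because the identity is nonresonant.

\medskip
\begin{proof}[Proof of Theorem \ref{res:main}(i)]
By Lemma \ref{res:flat}, $A_{a,V}$ is flat for all $a\in\mC$. It remains to find
a model at $\infty$ that is nonresonant there. Put $z=1/a$. For small $z$, the
contraction principle in the norm $|\cdot|_\rho$ gives solutions close to $I$ of
\[
\Phi_+=(I-zV-z^2\Phi)^{-1},\qquad\Psi=(I-zV-z^2\Psi_+)^{-1}.
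\]
They are holomorphic in $z$ and equal to $I$ at $z=0$. For $z\neq0$, direct
multiplication shows that
\[
A_{a,V}\begin{pmatrix}I&z\Psi\\z\Phi&I\end{pmatrix}
=\begin{pmatrix}I&z\Psi_+\\z\Phi_+&I\end{pmatrix}
\begin{pmatrix}z^{-1}\Phi_+^{-1}&0\\0&z\Psi\end{pmatrix}.
\]
The adjoint of the last matrix acts on the off-diagonal blocks with factors
$z^{\mp2}$, so it expands one and contracts the other. Hence
$\Ad(\Phi_+^{-1})\oplus\Ad\Psi$ is a model at $\infty$. At $z=0$ it is the
identity. Proposition \ref{res:global}, applied on the whole sphere, completes
the proof.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Cocycles close to constants}

We prove Corollary \ref{res:local}. Let $G$ consist of the logarithms of the
moduli of the eigenvalues of $A_0$, and let $\delta=\rho/(4d^3)$. Put
\[
\eps=\inf\big\{|(\la-A_0)^{-1}|^{-1}:\
\operatorname{dist}(\log|\la|,G)\geq\delta\big\}>0 .
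\]
Suppose that $|A-A_0|_\rho<\eps$, $|\Im\te|<\rho$ and
$\operatorname{dist}(g,G)\geq\delta$. Then the operator
$(w_n)\mapsto(e^gw_{n+1}-A(\te+n\alpha)w_n)$ is invertible on $\ell^2$. As in the
proof of Lemma \ref{res:flat}, $g$ is not a Lyapunov exponent of any
$A(\cdot+\ii y)$ with $|y|<\rho$. That lemma shows that $A$ is flat, and Theorem
\ref{res:arc} applies.\hfill$\Box$

\subsection{Bloch waves and real conjugations}

We prove Corollary \ref{res:bloch}. Let $Z$ reduce $A_{a,V}$ to $\Lambda$. If
$\Lambda$ has no eigenvalue of modulus one, the cocycle has an exponential
dichotomy, and variation of constants inverts $H_{V,\omega,\phi}-a$ on $\ell^2$.
So, for $a$ in the spectrum, there are $v\neq0$ and $\varphi\in\mR$ with
$\Lambda v=e^{\ii\varphi}v$. The first $m$ components of $Zv$ give the function
$f$.

Now let $V$ be real. Let $E_\la$ be the generalized eigenspaces of the operator
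$T$ of $A_{a,V}$ on analytic functions. Explicitly,
\[
E_\la=\bigoplus_ke^{\ii k\te}Z(\te)\ker(\Lambda-\la e^{\ii k\alpha})^{2m}.
\]
Choose one $\la$ in each class of eigenvalues of $\Lambda$ modulo
$e^{\ii\alpha\mZ}$. Bases of the corresponding spaces $E_\la$ together form the
columns of a reducing conjugation.

Since $T$ is real, $\overline{E_\la}=E_{\bar\la}$. If $\la$ and $\bar\la$ are in
different classes, take them as representatives, and take a real basis of
$E_\la\oplus E_{\bar\la}$. If $\bar\la=\la e^{-\ii k\alpha}$, then
$\overline{E_\la}=e^{\ii k\te}E_\la$. The space $e^{\ii k\te/2}E_\la$ is then
invariant under $T$ and under complex conjugation, so it has a real basis of
$4\pi$-periodic functions. We obtain a real conjugation $Z'$ on $\mR/4\pi\mZ$ to
a real constant $\Lambda'$. Integrating $\det Z'=\det Z'_+\det\Lambda'$ gives
$\det\Lambda'=1$, so $\det Z'$ is constant. Rescaling one column makes it equal
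to one.\hfill$\Box$

\end{document}
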